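\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mus}{\mu_{\sigma}}
\newcommand{\mue}{\mu_{\eps}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}

\begin{document}

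\title[Nonlinear distributed-order wave equations]{Nonlinear distributed-order time-fractional wave equations: shocks disappear in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fractional and distributed-order constitutive laws smooth the wave front in a linear viscoelastic body, even when the wave speed is finite. In this work we study what remains of this effect when the elastic response is nonlinear. The motion is then governed by a quasilinear hyperbolic system whose dissipation is of lower order than its nonlinearity. We prove that, in a bounded body of dimension at most three, every weak solution satisfying the energy inequality becomes $C^\infty$ in time, with values in $H^3$, after a finite time. The data may be arbitrarily large, and the initial strain may be discontinuous. The waiting time depends only on the size of the data and tends to zero with the energy. The memory only has to satisfy a Dini condition, which holds for the fractional Zener law of every order and for all non-exceptional distributed-order solids with finite wave speed.
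\end{abstract}

\maketitle

\section{Introduction}

A viscoelastic body with distributed-order memory and nonlinear elastic response is described by the balance of momentum, a constitutive law, and the definition of the strain:
\begin{align}
\Div\sigma&=\partial_t^2u, \label{eq:motion}\\
\int_0^1{}_0D_t^\alpha\sigma\dif\mus(\alpha)&=\int_0^1{}_0D_t^\alpha g(\eps)\dif\mue(\alpha), \label{eq:law}\\
\eps&=\nabla u. \label{eq:strain}
\end{align}
The displacement $u$, the stress $\sigma$ and the strain $\eps$ depend on $x\in\Omega\subset\R^n$, $n\le3$, and on $t>0$. The operator ${}_0D_t^\alpha$ is the Riemann--Liouville derivative, $\mus$ and $\mue$ are positive measures on $[0,1]$, and $g=DW$ is the gradient of a stored energy. The energy may depend on the symmetric part of $\eps$ only, so nonlinear small-strain elasticity is included. Laws in which a linear memory acts on a nonlinear function of the strain are known as quasilinear viscoelasticity \cite{Fung} or as MacCamy's model \cite{MacCamy}.

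The linear case $g(\eps)=\eps$ on the line was studied in \cite{KOZ} and by Broucke and Oparnica \cite{BO}. The latter authors found a thermodynamical restriction on the two measures which makes the problem well posed. They also showed that, apart from an explicit family of exceptional models, the fundamental solution is smooth across the wave front. Such smoothing is caused by a singularity of the memory kernel; see \cite{HR85,Pruss} for the general linear theory and \cite{GS} for recent work on heterogeneous media.

For solids with finite wave speed, the system \eqref{eq:motion}--\eqref{eq:strain} reduces to
\begin{equation}\label{eq:main}
\tau\,\partial_t^2u(t)+\int_0^tk(t-\zeta)\,\partial_t^2u(\zeta)\dif\zeta=\Div g(\nabla u(t)),
\end{equation}
where $\tau>0$ is the glass compliance and $k$ is the creep rate. In the fractional Zener model of order $\alpha\in(0,1)$, the kernel behaves like $t^{\alpha-1}$ near zero. A wave of frequency $\omega$ is then damped at a rate of order $\omega^{1-\alpha}$, whereas the nonlinearity steepens it at a rate of order $\omega$.

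The question whether a singular kernel can smooth the discontinuities of a nonlinear wave goes back to the 1980s; see \cite{RHN}. For smooth kernels, large smooth solutions can break down \cite{Daf86}. For singular kernels, small smooth data give global smooth solutions \cite{HR86,Lon91}, and large data give global weak solutions \cite{Lon78,Eng91,Gri94}. The regularity results for large data in \cite{Eng95,Eng96} concern the case $\tau=0$, in which the wave speed is infinite and the equation is of parabolic type. For $\tau>0$ we know of no result which excludes shocks from the weak solutions on any time interval.

Scalar models suggest that shocks cannot be excluded for all times. The Burgers equation with dissipation of order less than one forms shocks \cite{ADV}, and a conservation law with memory can keep an initial discontinuity \cite{Gri01}. For some scalar equations it is also known that singularities disappear after a finite time \cite{Sil,CCS,Kis}, as they do in Leray's theory of the Navier--Stokes equations \cite{Leray}. These scalar results rest on maximum principles, which are not available for \eqref{eq:main}.

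\bigskip

This paper has three goals. First, we isolate a Dini condition \eqref{D} on the attenuation of the material. We check it for all non-exceptional models of \cite{BO} that describe solids with finite wave speed. For strongly monotone $g$ we then construct weak solutions satisfying the energy inequality, by arguments that are essentially known.

Next, we show that any such solution is smooth during a time interval on which its energy is small (Theorem \ref{th:small}). The solution is not assumed to be bounded or to have bounded variation, and $W$ need not be convex.

Finally, we deduce the main result (Theorem \ref{th:main}). For data $u_0,v_0\in H^1_0(\Omega)$ of any size, every weak solution satisfying the energy inequality obeys
\[
u\in C^\infty\bigl((T_*,\infty);H^3(\Omega)\bigr)
\]
for some finite $T_*$, which depends only on the body and on the size of the data. In particular, the velocity and the strain are continuous after the time $T_*$. In one dimension the solution is then classical.

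The proof improves the regularity one scale at a time and adds up the waiting times. This scheme is due to Silvestre \cite{Sil} in the scalar case; see also \cite{CCS,Kis}. We replace the maximum principle by the relative energy of Dafermos and DiPerna \cite{Daf79,DiP}, together with a commutator estimate in the spirit of \cite{CET}. The memory adds a difficulty of its own. It stores the spatial singularities of the past, so that in general the solution never becomes smooth in $x$. We therefore iterate over frequencies in \emph{time}. A time average of $u$ is still too rough in $x$ to serve as a comparison function. We average the elastic force $-\Div g(\nabla u)$ instead, and compare $u$ with the static displacement which the averaged force would produce.

\bigskip

Section \ref{sec:law} contains the assumptions on the material, and Section \ref{sec:existence} treats existence and decay. In Section \ref{sec:static} we study the static problem. The iteration is carried out in Section \ref{sec:smooth}, and the main theorem is proved in Section \ref{sec:shocks}.

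\subsection{Notation}

\subsubsection*{Function spaces}
The domain $\Omega\subset\R^n$, $n\le3$, is bounded and has smooth boundary. The displacement takes values in $\R^N$ and vanishes on $\partial\Omega$. We write $\nm{\cdot}=\nm{\cdot}_0$ for the norm of $L^2$, $\nm{u}_1=\nm{\nabla u}$ for that of $H^1_0$, and $\nm{\cdot}_{-1}$ for the dual norm of $H^{-1}$. All pairings are denoted by $\ip{\cdot}{\cdot}$. We set
\[
Y=L^4(\Omega),\qquad Z=W^{2,4}(\Omega)\cap H^1_0(\Omega)\subset C^1(\overline\Omega).
\]
The inequalities $\nm{G}^2\le\nm{G}_{-1}\nm{G}_1$ and $\nm{G}_{L^6}\lesssim\nm{G}_1$, together with H\"older's inequality, give
\begin{equation}\label{eq:interp}
\nm{G}_Y\lesssim\nm{G}_{-1}^{1/8}\nm{G}_1^{7/8},\qquad G\in H^1_0.
\end{equation}

\subsubsection*{Functions of time}
Time derivatives are written $b'$ and $b^{(m)}$, and $*$ is convolution on the whole time axis. Memory kernels vanish for negative times. For an interval $I$, we denote by $I[\delta]$ the set of points whose distance to $\R\setminus I$ exceeds $\delta$. For $j=-1,0,1$ we put
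\[
\nm{b}_{I,j}=\Bigl(\int_I\nm{b(t)}_j^2\dif t\Bigr)^{1/2}.
\]
Implicit constants may always depend on $\Omega$, $W$, $\tau$, $k$ and the orders of the derivatives involved.

\section{The constitutive law}\label{sec:law}

We study \eqref{eq:main} under the following assumption:
\begin{equation}\label{K}\tag{\textbf{K}}
\tau>0,\qquad k(t)=\int_{(0,\infty)}\mathrm{e}^{-\lambda t}\dif\mu(\lambda),\qquad \rho:=\tau+\int_0^\infty k(t)\dif t<\infty,
\end{equation}
where $\mu$ is a non-zero positive measure. The function $\nu=-k'$ is positive and decreasing on $(0,\infty)$, and
\begin{equation}\label{eq:kmoments}
\int_0^\infty t^m|k^{(m)}(t)|\dif t=m!\,(\rho-\tau),\qquad m\ge0.
\end{equation}
The attenuation at frequency $\omega$ is measured by
\[
d(\omega)=\int_0^\infty(1-\cos\omega\zeta)\,\nu(\zeta)\dif\zeta=\int\frac{\omega^2}{\lambda^2+\omega^2}\dif\mu(\lambda).
\]
The second expression shows that $d$ increases with $|\omega|$, that $\sup d=k(0^+)$, and that
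\begin{equation}\label{eq:doubling}
d(\delta\omega)\ge\delta^2d(\omega),\qquad 0<\delta\le1.
\end{equation}
Our second assumption is the Dini condition
\begin{equation}\label{D}\tag{\textbf{D}}
\int_1^\infty\frac{\dif\omega}{\omega\,d(\omega)}<\infty.
\end{equation}
It implies $k(0^+)=\infty$. Waiting times will be expressed through the function
\[
\vartheta(h)=h^{1/2}+\int_{1/h}^\infty\frac{\dif\omega}{\omega\,d(\omega)},
\]
which tends to zero as $h\to0$.

\subsection*{Distributed-order models}
Put $\Phi_\sigma(s)=\int s^\alpha\dif\mus(\alpha)$, $\Phi_\eps(s)=\int s^\alpha\dif\mue(\alpha)$ and $\Psi=\sqrt{\Phi_\sigma/\Phi_\eps}$. The thermodynamical restriction of \cite{BO} reads
\begin{equation}\label{T}\tag{\textbf{T}}
\mue(\alpha)\times\mus(\beta)-\mus(\alpha)\times\mue(\beta)\ge0\quad\text{on }\{\alpha>\beta\}.
\end{equation}
Under this restriction, $\Psi(s)^2$ has a limit $\tau\in[0,\infty)$ as $s\to\infty$ and a limit $\rho\in[\tau,\infty]$ as $s\to0$ \cite[Proposition 4.4 and Section 6]{BO}. We consider the models with $0<\tau<\rho<\infty$. These are the solids that have finite wave speed and are not purely elastic. Such a model is called \emph{exceptional} if $\mus=a\delta_0+\tau\mu_1$ and $\mue=b\delta_0+\mu_1$, where $\mu_1$ is a positive measure with no mass at $0$ whose support contains $1$. For every other model, \cite[Lemma 5.1]{BO} provides an $\eta>-1$ such that
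\begin{equation}\label{eq:BO}
|\Im\Psi(\I\omega)|\gtrsim\omega^\eta,\qquad\omega\to\infty.
\end{equation}

\begin{lemma}\label{lem:models}
Assume \eqref{T} and $0<\tau<\rho<\infty$. Then $\Psi^2-\tau$ is the Laplace transform of a kernel $k$ satisfying \eqref{K}. If the model is not exceptional, then $d(\omega)\gtrsim\omega^{1+\eta}$ for large $\omega$, and \eqref{D} holds.
\end{lemma}

\begin{proof}
By \cite[Lemma 2.1]{BO}, $\Phi_\eps$ has no zeros on $\C\setminus(-\infty,0]$. So $\Psi^2$ is holomorphic there, and it is positive on $(0,\infty)$. For $0<\arg s<\pi$, the number $-|\Phi_\eps(s)|^2\Im\Psi(s)^2$ is the integral of $|s|^{\alpha+\beta}\sin((\alpha-\beta)\arg s)$ over $\{\alpha>\beta\}$ against the measure in \eqref{T}. Hence $\Im\Psi(s)^2\le0$. These properties characterize Stieltjes functions \cite[Corollary 7.4]{SSV}, so that
\[
\Psi(s)^2=\tau+\int_{[0,\infty)}\frac{\dif\mu(\lambda)}{s+\lambda}
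\]
for a positive measure $\mu$. Letting $s\to0$ gives $\mu(\{0\})=0$ and $\int\lambda^{-1}\dif\mu=\rho-\tau$. This is \eqref{K}. Finally,
\[
d(\omega)=-\omega\Im\Psi(\I\omega)^2=2\omega\Re\Psi(\I\omega)\,|\Im\Psi(\I\omega)|,
\]
and we apply \eqref{eq:BO} together with $\Psi(\I\omega)\to\sqrt\tau$.
\end{proof}

After a Laplace transform, \eqref{eq:law} says that multiplication by $\Psi^2$ turns $\sigma$ into $g(\eps)$. Taking the divergence and using \eqref{eq:motion} leads to \eqref{eq:main}.

\subsubsection*{Special cases}
For the fractional Zener law, $\Psi(s)^2=(1+\tau s^\alpha)/(1+s^\alpha)$ with $0<\tau<1$, and $d(\omega)\asymp\omega^{1-\alpha}$ for large $\omega$. Thus \eqref{D} holds for every $\alpha\in(0,1)$. It also holds for the exponential model $\dif\mus=\tau^\alpha\dif\alpha$, $\dif\mue=\dif\alpha$, for which $d(\omega)\asymp\omega/(\log\omega)^2$.

Now take an exceptional model with $a>\tau b>0$ and $\dif\mu_1=(1-\alpha)^{\gamma-1}\dif\alpha$, $\gamma>0$. Then $d(\omega)\asymp(\log\omega)^\gamma$ by \cite[Lemma 2.2]{BO}, and \eqref{D} holds exactly when $\gamma>1$. A linear wave of frequency $\omega$ which travels a distance $x$ is damped by the factor $\exp(-(1+o(1))\,x\,d(\omega)/(2\sqrt\tau))$. So $\gamma>1$ is also the exact range in which the linear damping beats every power of $\omega$.

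\subsection*{The elastic response}
Let $W\in C^\infty(\R^{N\times n})$ and $g=DW$, with $W(0)=0$ and $g(0)=0$. We write
\[
A(u)=-\Div g(\nabla u),\qquad\cW(u)=\int_\Omega W(\nabla u)\dif x,
\]
and assume, for some $c_0>0$, that
\begin{equation}\label{W}\tag{\textbf{W}}
D^2W\text{ and }D^3W\text{ are bounded},\qquad\ip{A(u)}{u}\ge c_0\nm{u}_1^2\quad\text{for }u\in H^1_0.
\end{equation}
Then $A\colon H^1_0\to H^{-1}$ is Lipschitz, and $\cW(u)=\int_0^1\ip{A(\theta u)}{u}\dif\theta\asymp\nm{u}_1^2$. For the existence theorem, and only there, we need the stronger inequality
\begin{equation}\label{M}\tag{\textbf{M}}
\ip{A(u)-A(\bar u)}{u-\bar u}\ge c_0\nm{u-\bar u}_1^2,\qquad u,\bar u\in H^1_0.
\end{equation}
It holds if $W$ is uniformly convex. By Korn's inequality it also holds if $N=n$ and $W$ is a uniformly convex function of the symmetric part of its argument.

From now on \eqref{K}, \eqref{D} and \eqref{W} are in force.

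\section{Existence and decay of solutions}\label{sec:existence}

Let $u_0,v_0\in H^1_0$ be the initial displacement and velocity. We always extend $u$ by $u(t)=u_0+tv_0$ for $t<0$, and we put
\[
v=u',\qquad F=A(u),\qquad Jb=\tau b+k*b.
\]
Then \eqref{eq:main} becomes $(Jv)'=-F$ for $t>0$. The energy, the dissipation and the initial energy are
\begin{gather*}
E=\frac\tau2\nm{v}^2+\cW(u)+\frac12\,k*\nm{v}^2,\qquad
D(t)=\frac12\int_0^\infty\nu(\zeta)\nm{v(t)-v(t-\zeta)}^2\dif\zeta,\\
E_0=\frac\rho2\nm{v_0}^2+\cW(u_0).
\end{gather*}
For a bounded Lipschitz function $b$, integration by parts gives
\begin{equation}\label{eq:marchaud}
(k*b)'(t)=\int_0^\infty\nu(\zeta)\bigl(b(t)-b(t-\zeta)\bigr)\dif\zeta.
\end{equation}
Applying this to $v$ and to $\nm{v}^2$, one finds that smooth solutions satisfy $E'+D=0$. A shock dissipates additional energy, which motivates the following definition.

\begin{definition}\label{def:adm}
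An \emph{admissible solution} is a function $u\in L^\infty(0,\infty;H^1_0)$, with $v\in L^\infty(0,\infty;L^2)$ and $u(0)=u_0$, such that
\[
Jv(t)+\int_0^tF(\zeta)\dif\zeta=\rho v_0\quad\text{for almost every }t>0,
\]
and such that, for all non-negative $\psi\in C^1_c([0,\infty))$,
\begin{equation}\label{eq:energy}
\int_0^\infty\psi D\dif t\le\psi(0)E_0+\int_0^\infty\psi'E\dif t.
\end{equation}
We say that the solution has \emph{size} $R$ if $\nm{u_0}_1+\nm{v_0}_1\le R$.
\end{definition}

By \eqref{eq:energy}, $E$ agrees almost everywhere on $(0,\infty)$ with a non-increasing function bounded by $E_0$, and $\int_0^\infty D\dif t\le E_0$. A solution of size $R$ therefore satisfies
\begin{equation}\label{eq:apriori}
\nm{v(t)}\lesssim R,\qquad\nm{u(t)}_1\lesssim R\,(1+\max(-t,0)),\qquad t\in\R.
\end{equation}
Moreover, a mollification in time shows that
\begin{equation}\label{eq:test}
\int\ip{F}{b}\dif t=\int\ip{Jv}{b'}\dif t
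\end{equation}
whenever $b\in L^2(\R;H^1_0)$ has compact support in $(0,\infty)$ and $b'\in L^2(\R;L^2)$.

The next theorem is close to results in \cite{Lon78,Eng91,Gri94}. We include a proof because we need the energy inequality in the form \eqref{eq:energy}.

\begin{theorem}\label{th:existence}
If \eqref{M} holds, then an admissible solution exists for all $u_0,v_0\in H^1_0$.
\end{theorem}

\begin{proof}
Let $\Pi_j$ be the projection onto the first $j$ eigenfunctions of the Dirichlet Laplacian. Replace $A$, $u_0$, $v_0$ by $\Pi_jA$, $\Pi_ju_0$, $\Pi_jv_0$. Then \eqref{eq:main} is a finite-dimensional Volterra equation for $u''$ with a Lipschitz nonlinearity. The contraction principle, in an exponentially weighted norm, gives a global $C^2$ solution $u^j$, and this solution satisfies $(E^j)'+D^j=0$. Along a subsequence, $u^j\to u$ weakly-$*$ in $L^\infty(0,\infty;H^1_0)$ and locally uniformly in $L^2$, while $v^j$ stays bounded in $L^\infty(\R;L^2)$.

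For $a\in L^1(\R)$ we have $a*v^j(t)\to a*v(t)$ in $L^2$ for each $t$. Indeed, this is clear when $a$ is the indicator function of an interval, and the general case follows by density. Take $a=\nu\mathbf 1_{(\delta,\infty)}/k(\delta)$, which has integral one. Jensen's inequality gives
\[
\int_0^\infty\nm{v^j-a*v^j}^2\dif t\le\frac2{k(\delta)}\int_0^\infty D^j\dif t\lesssim\frac1{k(\delta)}.
\]
Since $k(0^+)=\infty$, it follows that $v^j\to v$ in $L^2_{\mathrm{loc}}([0,\infty);L^2)$.

For $0\le\psi\in C_c^\infty(0,\infty)$ we now get
\[
\int\psi\ip{A(u^j)}{u^j-\Pi_ju}\dif t=\int\bigl\langle Jv^j,(\psi(u^j-\Pi_ju))'\bigr\rangle\dif t\to0.
\]
As $\Pi_ju\to u$ strongly and $u^j\to u$ weakly in $L^2_{\mathrm{loc}}([0,\infty);H^1_0)$, this implies $\int\psi\ip{A(u^j)-A(u)}{u^j-u}\dif t\to0$. By \eqref{M} and the uniform bound, $u^j\to u$ strongly in that space. We can therefore pass to the limit in the equation, and $E^j\to E$ in $L^1_{\mathrm{loc}}([0,\infty))$. Fatou's lemma gives \eqref{eq:energy}.
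\end{proof}

\begin{lemma}\label{lem:decay}
As $t\to\infty$, $E(t)\to0$ uniformly over all admissible solutions of size $R$.
\end{lemma}

\begin{proof}
Constants may depend on $R$. Let $L\ge1$, and let $K\ge1/\nu(L)$ be an integer. One of the $K$ consecutive intervals of length $L$ in $[0,KL]$, call it $I$, satisfies $\int_ID\dif t\lesssim\nu(L)$. Since $\nu$ decreases,
\[
\iint_{I\times I}\nm{v(t)-v(\zeta)}^2\dif t\dif\zeta\lesssim1.
\]
The mean of $v$ over $I$ has norm $O(1/L)$, because $u$ is bounded. Hence $\int_I\nm{v}^2\dif t\lesssim1/L$, and so $\int_I\nm{v}\dif t\lesssim1$.

Choose $\psi\ge0$ supported in $I$ and equal to $1$ on the middle half $I_1$ of $I$, with $\int|\psi'|\dif t=2$. Then \eqref{W} and \eqref{eq:test} give
\[
c_0\int_{I_1}\nm{u}_1^2\dif t\le\int\ip{Jv}{\psi v+\psi'u}\dif t\lesssim1.
\]
Splitting $k*\nm{v}^2$ at the lag $L/4$, we see that the mean of $E$ over $I_1$ is $\lesssim1/L+\int_{L/4}^\infty k\dif t$. By monotonicity, $E(t)$ has the same bound for $t\ge KL$. This bound tends to zero as $L\to\infty$.
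\end{proof}

\section{The static problem}\label{sec:static}

We now solve $A(V)=G$ for small $G\in Y$, and compare $V$ with an arbitrary displacement of finite energy. It is important that this second displacement may have an unbounded gradient.

\begin{lemma}\label{lem:static}
There are a ball $\cB=\{\nm{G}_Y<\delta_0\}$ and a smooth map $\Theta\colon\cB\to Z$, with $A(\Theta(G))=G$ and $\Theta(0)=0$, such that the following statements hold uniformly for $G\in\cB$.
\begin{enumerate}
\item[(i)] Each derivative of $\Theta$ is bounded. The derivative $M(G)=D\Theta(G)$ extends to a symmetric operator $H^{-1}\to H^1_0$ which depends smoothly on $G$. For $p\ge1$,
\begin{equation}\label{eq:tame}
\nm{D^p\Theta(G)[G_1,\dots,G_p]}_1\lesssim\nm{G_1}_{-1}\nm{G_2}_Y\cdots\nm{G_p}_Y.
\end{equation}
\item[(ii)] For $u\in H^1_0$, put $V=\Theta(G)$, $z=u-V$, $f=A(u)-G$ and $q=z-M(G)f$. Then
\begin{gather}
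\nm{z}_1^2\asymp\nm{f}_{-1}^2\asymp\ip{f}{z},\qquad|\cW(u)-\cW(V)-\ip{G}{z}|\lesssim\nm{f}_{-1}^2,\label{eq:coercive}\\
\nm{q}_{L^{4/3}}\lesssim\nm{f}_{-1}^2,\qquad\nm{q}\lesssim\nm{f}_{-1}^{11/7}.\label{eq:q}
\end{gather}
\item[(iii)] If a curve $G(t)\in\cB$ is smooth with values in $H^1$, then $\Theta(G(t))$ is smooth with values in $H^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $u$ by $\theta u$ in \eqref{W} and letting $\theta\to0$, we see that the constant coefficient operator $DA(0)$ is coercive on $H^1_0$. It is thus strongly elliptic, and by \cite{ADN} it is an isomorphism $Z\to Y$ and $H^3\cap H^1_0\to H^1$. Since $n\le3$, the space $W^{1,4}$ is a Banach algebra. So $A\colon Z\to Y$ is smooth, and each of its derivatives is bounded on bounded sets. The inverse function theorem provides $\Theta$. By decreasing $\delta_0$, we make $V=\Theta(G)$ as small in $Z$ as we wish.

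(i) The operator $DA(V)=-\Div(Dg(\nabla V)\nabla\,\cdot\,)$ is a small perturbation of $DA(0)$, both as a map $Z\to Y$ and as a map $H^1_0\to H^{-1}$. It is symmetric, and in both settings it depends smoothly on $V\in Z$. Differentiating $M(G)=DA(\Theta(G))^{-1}$ repeatedly shows that all derivatives of $M$ are bounded on $\cB$ in both operator norms. This gives (i).

(ii) As $D^3W$ is bounded,
\[
|g(\nabla V+\nabla z)-g(\nabla V)-g(\nabla z)|\lesssim|\nabla V||\nabla z|.
\]
So \eqref{W} gives $\ip{f}{z}\ge\frac12c_0\nm{z}_1^2$ if $\delta_0$ is small. The rest of \eqref{eq:coercive} follows from this and the boundedness of $D^2W$. Next, $DA(V)q=\Div\mathcal N$, where
\[
\mathcal N=g(\nabla u)-g(\nabla V)-Dg(\nabla V)\nabla z,\qquad|\mathcal N|\lesssim|\nabla z|^2.
\]
For $G_1\in Y$ we have $\nm{\nabla M(G)G_1}_{L^\infty}\lesssim\nm{G_1}_Y$. Therefore
\[
|\ip{G_1}{q}|=\Bigl|\int_\Omega\mathcal N:\nabla M(G)G_1\dif x\Bigr|\lesssim\nm{G_1}_Y\nm{z}_1^2,
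\]
which is the first bound in \eqref{eq:q}. The second one follows from $\nm{q}_{L^6}\lesssim\nm{q}_1\lesssim\nm{f}_{-1}$ and $\nm{q}\le\nm{q}_{L^{4/3}}^{4/7}\nm{q}_{L^6}^{3/7}$.

(iii) Write $A(V)=\mathcal A_VV$, where $\mathcal A_V$ is the linear second order operator in non-divergence form with coefficients $-Dg(\nabla V)$. These coefficients differ from those of $DA(0)$ by a small element of $W^{1,4}$, and multiplication by such an element is bounded on $Y$ and on $H^1$. Hence $\mathcal A_V$ is an isomorphism $Z\to Y$ and $H^3\cap H^1_0\to H^1$, and it depends smoothly on $V\in Z$. The claim follows from $V=\mathcal A_V^{-1}G$.
\end{proof}

\section{Smoothness of solutions with small energy}\label{sec:smooth}

In this section $u$ is an admissible solution of size $R$. We put $U=(v,F)$ and $\nm{U}_I=\nm{v}_{I,0}+\nm{F}_{I,-1}$. Fix an integer $\ell\ge32$ and let $r=\ell(\ell+1)$. Choose $\varphi\in C_c^\infty(-1,1)$ with integral one whose moments of orders $1,\dots,r$ vanish. Constants may depend on $R$, $\ell$ and $\varphi$.

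For $0<h<1$ and a function $b$ of time, let $b_h=\varphi_h*b$, where $\varphi_h(t)=h^{-1}\varphi(t/h)$. By Taylor's formula there are kernels $\kappa_{m,h}$, supported in $[-h,h]$ and bounded by $C/h$, such that
\begin{equation}\label{eq:taylor}
b-b_h=h^m\kappa_{m,h}*b^{(m)},\qquad1\le m\le r.
\end{equation}
We have $v_h=u_h'$, and $v_h(t)=v_0$ for $t<-h$. So \eqref{eq:apriori} gives $\nm{v_h^{(m)}(t)}_1\lesssim h^{-m-1}$ for all $t\in\R$. Mollifying the equation, we obtain
\begin{equation}\label{eq:Fh}
(Jv_h)'=-F_h,\qquad\nm{F_h^{(m)}(t)}_1\lesssim h^{-m-2}\qquad\text{for }t>h.
\end{equation}
Thus the averaged force lies in $H^1_0$, although $F$ itself is only known to lie in $H^{-1}$.

\subsection*{Improvement at one scale}
Let $B\ge1$, let $h^\ell\le e\le h^{32}$, and let $I\subset(h,\infty)$ be an interval of length at most one. We call $u$ \emph{$(B,e)$-flat on $I$ at scale $h$} if
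\begin{gather}
F_h(t)\in\cB,\qquad\nm{F_h^{(m)}(t)}_Y\le Bh^{1-m}\qquad(t\in I,\ 1\le m\le r+1),\label{eq:flat1}\\
\nm{U-U_h}_I\le Be,\qquad h^m\nm{U_h^{(m)}}_I\le Be\qquad(\ell<m\le r+1).\label{eq:flat2}
\end{gather}
Our aim is to remove the factor $B$ from the bound for $U-U_h$, at the price of shortening $I$ slightly. In this subsection we assume flatness and let constants depend on $B$. We write
\[
w=v-v_h,\qquad y=u-u_h,\qquad G=F_h,\qquad f=F-G,
\]
and on $I$ we define $V=\Theta(G)$, $M=M(G)$, $z=u-V$ and $q=z-Mf$. Note that $y'=w$ and $(Jw)'=-f$ on $I$.

Let $T$ be a number with $h^{1/2}\le T\le1$; the constants will not depend on it. Choose a smooth function $\beta\colon\R\to[0,1]$ with $\beta=0$ on $(-\infty,T/2]$, $\beta=1$ on $[T,\infty)$ and $|\beta^{(m)}|\lesssim T^{-m}$. By \eqref{eq:kmoments},
\begin{equation}\label{eq:far}
\nm{(\beta k)^{(m)}}_{L^1}\lesssim T^{-m},\qquad\nm{(\beta\nu)^{(m)}}_{L^1}\lesssim T^{-m-1}.
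\end{equation}
The solution is not assumed to be small or regular before $I$. The first estimate of the next lemma shows that this does no harm.

\begin{lemma}\label{lem:past}
For every $a\in W^{r,1}(\R)$ we have
\begin{equation}\label{eq:past}
\sup_t\nm{a*w(t)}\lesssim e\,T^r\nm{a^{(r)}}_{L^1}.
\end{equation}
Moreover, $\nm{Jw}_{I[T],0}\lesssim e$ and $\nm{y}_{I[h],0}\lesssim he$.
\end{lemma}

\begin{proof}
We have $a*w=(a-a_h)*v$. By \eqref{eq:taylor} and \eqref{eq:apriori}, its norm is $\lesssim h^r\nm{a^{(r)}}_{L^1}$. Since $(h/T)^r\le h^{r/2}\le e$, this gives \eqref{eq:past}.

Now write $k=(1-\beta)k+\beta k$. The first part is supported in $[0,T]$, so its contribution to $Jw$ is bounded by \eqref{eq:flat2}. The contribution of the second part is bounded by \eqref{eq:past} and \eqref{eq:far}. Finally, \eqref{eq:taylor} gives
\[
y=h\kappa_{1,h}*w+\bigl(u_h-(u_h)_h\bigr)=h\kappa_{1,h}*w+h^r\kappa_{r,h}*v_h^{(r-1)},
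\]
and \eqref{eq:flat2} applies to both terms.
\end{proof}

We next compare the averaged displacement $u_h$ with $V$. Their difference consists of a commutator, which gains a factor $h$, and a superlinear term, which is small in the weaker norm of $L^2$.

\begin{lemma}\label{lem:comm}
On $I[h]$ we have $u_h-V=c+q_h$, where
\[
\nm{c}_{I[h],1}+h\nm{c'}_{I[h],1}\lesssim he,\qquad\nm{q_h^{(m)}}_{I[h],0}\lesssim h^3e\quad(m=0,1,2).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:q} and H\"older's inequality, $\int_I\nm{q}\dif t\lesssim e^{11/7}$. Young's inequality then bounds $\nm{q_h^{(m)}}_{I[h],0}$ by $Ch^{-m-1/2}e^{11/7}$. This suffices, because $e^{4/7}\le h^{18}$.

Since $u=V+Mf+q$ and $f_h=G-G_h$, the remaining term is
\[
c=\bigl((Mf)_h-Mf_h\bigr)+M(G-G_h)-(V-V_h).
\]
For a kernel $a$, write $[a,M]b=a*(Mb)-M(a*b)$, and put $X_m=V^{(m)}-MG^{(m)}$. Then \eqref{eq:taylor} gives
\begin{equation}\label{eq:c}
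c=[\varphi_h,M]f-h^r[\kappa_{r,h},M]G^{(r)}-h^r\kappa_{r,h}*X_r.
\end{equation}
By \eqref{eq:tame} and \eqref{eq:flat1}, the time derivative $M'$ is bounded as an operator $H^{-1}\to H^1_0$. Hence
\[
\nm{[a,M]b}_{I[h],1}\lesssim h\nm{a}_{L^1}\nm{b}_{I,-1}
\]
when $a$ is supported in $[-h,h]$. So the first two terms of \eqref{eq:c} have norm $\lesssim he$. The identities
\begin{align*}
([\varphi_h,M]f)'&=[\varphi_h',M]f-M'f_h,\\
([\kappa_{r,h},M]G^{(r)})'&=[\kappa_{r,h},M]G^{(r+1)}+[\kappa_{r,h},M']G^{(r)}
\end{align*}
show that the derivatives of these two terms have norm $\lesssim e$.

For the third term, note that $X_r'=X_{r+1}-M'G^{(r)}$. It is therefore enough to prove
\begin{equation}\label{eq:X}
\nm{X_m}_{I,1}\lesssim h^{1-m}e,\qquad m=r,\,r+1.
\end{equation}
By the chain rule, $X_m$ is a linear combination of terms
\[
D^p\Theta(G)[G^{(m_1)},\dots,G^{(m_p)}],\qquad p\ge2,\quad m_1\ge\dots\ge m_p\ge1,\quad\textstyle\sum m_i=m.
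\]
Suppose that $m_1>\ell$. We apply \eqref{eq:tame}, using \eqref{eq:flat2} for the first factor and \eqref{eq:flat1} for the others. This gives the bound $h^{p-1-m}e\le h^{1-m}e$. If $m_1\le\ell$, then $p\ge r/\ell=\ell+1$. We use \eqref{eq:flat1} for all factors and get the bound $h^{p-m}\le h^{\ell+1-m}\le h^{1-m}e$. This proves \eqref{eq:X}.
\end{proof}

\begin{proposition}\label{prop:improve}
For every $B\ge1$ there are $\Lambda\ge1$ and $h_*>0$ with the following property. If $h\le h_*$ and $u$ is $(B,e)$-flat on $I$ at scale $h$, then
\[
\nm{U-U_h}_{I[4T]}\le e,\qquad\text{where }T=h^{1/2}+\frac{\Lambda}{d(1/h)}.
\]
\end{proposition}

\begin{proof}
We may assume that $T\le1$, since otherwise $I[4T]$ is empty. The implicit constants below do not depend on $\Lambda$. Choose a smooth $\chi\colon\R\to[0,1]$, supported in $I[3T]$ and equal to $1$ on $I[4T]$, with $|\chi^{(m)}|\lesssim T^{-m}$. Put $\psi=\chi^2$.

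\medskip
\noindent\textbf{Step 1.} \emph{The relative energy inequality.} Define the iterated integral
\[
Q(b_1,b_2)=\int_0^\infty\nu(\zeta)\int\psi(t)\ip{b_1(t)}{b_2(t)-b_2(t-\zeta)}\dif t\dif\zeta.
\]
Suppose that $b_1,b_2$ are bounded in $L^2$ and that $b_2$ is Lipschitz. Then both $Q(b_1,b_2)$ and $Q(b_2,b_1)$ converge, as their inner integrals are $O(\min(\zeta,1))$. By \eqref{eq:marchaud} and its adjoint,
\[
Q(b_1,b_2)=\int\psi\ip{b_1}{(k*b_2)'}\dif t,\qquad Q(b_2,b_1)=-\int\ip{(\psi b_2)'}{k*b_1}\dif t.
\]
In the same way, the identity $2\ip{b_1}{b_1-b_2}=\nm{b_1-b_2}^2+\nm{b_1}^2-\nm{b_2}^2$ shows that $Q(v,v)$ converges and equals $\int\psi D\dif t-\frac12\int\psi'\,(k*\nm{v}^2)\dif t$. So \eqref{eq:energy} reads
\[
Q(v,v)\le\int\psi'\Bigl(\frac\tau2\nm{v}^2+\cW(u)\Bigr)\dif t.
\]
We use \eqref{eq:test} with $b=\psi v_h$, and we pair the equation in \eqref{eq:Fh} with $\psi v$ and with $\psi v_h$. This gives
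\begin{align*}
Q(v_h,v)+Q(v,v_h)&=\tau\int\psi'\ip{v}{v_h}\dif t-\int\psi\bigl(\ip{F}{v_h}+\ip{G}{v}\bigr)\dif t,\\
Q(v_h,v_h)&=\frac\tau2\int\psi'\nm{v_h}^2\dif t-\int\psi\ip{G}{v_h}\dif t.
\end{align*}
Since $A(V)=G$, we also have $(\cW(V)+\ip{G}{z})'=\ip{G'}{z}+\ip{G}{v}$. Combining these relations, we find
\[
Q(w,w)\le\int\psi'H\dif t+\int\psi\bigl(\ip{f}{v_h}-\ip{G'}{z}\bigr)\dif t,
\]
where
\[
H=\frac\tau2\nm{w}^2+\cW(u)-\cW(V)-\ip{G}{z}.
\]
By Lemma \ref{lem:comm}, $v_h=MG'+c'+q_h'$. The symmetry of $M$ gives $\ip{f}{MG'}-\ip{G'}{z}=-\ip{G'}{q}$. Using $(Jw)'=-f$ on the term with $q_h'$, we arrive at
\[
Q(w,w)\le\int\Bigl(\psi'H-\psi\ip{G'}{q}+\psi\ip{f}{c'}+\bigl\langle Jw,(\psi q_h')'\bigr\rangle\Bigr)\dif t.
\]
The first term contributes $O(e^2/T)$ by \eqref{eq:coercive}. The second contributes $O(e^2)$ by \eqref{eq:q} and \eqref{eq:flat1}. The last two contribute $O(e^2)$ by Lemmas \ref{lem:past} and \ref{lem:comm}. Hence
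\begin{equation}\label{eq:Qupper}
Q(w,w)\lesssim e^2/T.
\end{equation}

\medskip
\noindent\textbf{Step 2.} \emph{The velocity.} Denote the Fourier transform in time by a hat. By Plancherel's theorem,
\begin{multline*}
Q(w,w)=\frac1{2\pi}\int d(\omega)\nm{\widehat{\chi w}(\omega)}^2\dif\omega\\
+\iint\nu(\zeta)\chi(t)\bigl(\chi(t-\zeta)-\chi(t)\bigr)\ip{w(t)}{w(t-\zeta)}\dif t\dif\zeta.
\end{multline*}
In the double integral we split $\nu=(1-\beta)\nu+\beta\nu$. In the first part both $t$ and $t-\zeta$ lie in $I$, so this part is $O(e^2T^{-1}\int\zeta\nu\dif\zeta)=O(e^2/T)$. For the second part, fix $t$ and put
\[
a(\zeta)=\beta(\zeta)\nu(\zeta)\bigl(\chi(t-\zeta)-\chi(t)\bigr).
\]
Then $\nm{a^{(r)}}_{L^1}\lesssim T^{-r-1}$ by \eqref{eq:far}. So \eqref{eq:past} shows that this part is $O(e^2/T)$ as well. With \eqref{eq:Qupper} we obtain
\begin{equation}\label{eq:diss}
\int d(\omega)\nm{\widehat{\chi w}(\omega)}^2\dif\omega\lesssim e^2/T.
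\end{equation}

Let $\delta=\Lambda^{-1/4}$. For $|\omega|\ge\delta/h$ we have $Td(\omega)\ge\delta^2\Lambda=\delta^{-2}$ by \eqref{eq:doubling}. So \eqref{eq:diss} bounds the $L^2$-norm of $\widehat{\chi w}$ over these frequencies by $C\delta e$. For $|\omega|\le\delta/h$ we use $\chi w=(\chi y)'-\chi'y$ and Lemma \ref{lem:past}, which give the bound $C(\delta+h/T)e$. Thus
\begin{equation}\label{eq:w}
\nm{\chi w}_{I,0}\lesssim\bigl(\Lambda^{-1/4}+h^{1/2}\bigr)e.
\end{equation}

\medskip
\noindent\textbf{Step 3.} \emph{The force.} We have $z=y+c+q_h$. By \eqref{eq:coercive} and $(Jw)'=-f$,
\[
\nm{\chi f}_{I,-1}^2\lesssim\int\psi\ip{f}{z}\dif t=\int\bigl\langle Jw,\psi w+\psi'y+(\psi q_h)'\bigr\rangle\dif t+\int\psi\ip{f}{c}\dif t.
\]
By Lemmas \ref{lem:past} and \ref{lem:comm}, the right hand side is $\lesssim e\nm{\chi w}_{I,0}+(h/T)e^2$. Together with \eqref{eq:w}, this yields
\[
\nm{U-U_h}_{I[4T]}\le C\bigl(\Lambda^{-1/8}+h^{1/4}\bigr)e.
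\]
It remains to take $\Lambda$ large and $h_*$ small.
\end{proof}

\subsection*{Iteration over the scales}
The Dini condition says that the lengths $T$ lost at the dyadic scales have a finite sum.

\begin{proposition}\label{prop:iterate}
For every $B_0\ge1$ there are $C,h_*>0$ with the following property. Let $h_0\le h_*$ and $\delta\le\delta_0/2$. Suppose that $u$ is $(B_0,h_0^{32})$-flat on $I$ at scale $h_0$, and that
\[
\nm{U-U_{h_0}}_I\le h_0^{32},\qquad\sup_I\nm{F_{h_0}}_Y\le\delta.
\]
Then, on $I_*=I[C\vartheta(h_0)]$, we have
\[
U\in H^{\ell-1}(I_*;L^2\times H^{-1}),\qquad\sup_{I_*}\nm{F}_Y\le\delta+Ch_0^2,
\]
and $F\in C^m(I_*;Y)$ for all integers $m\le\ell/8-2$.
\end{proposition}

\begin{proof}
Put $h_j=2^{-j}h_0$ and $e_j=2^{-j\ell}h_0^{32}$, so that $h_j^\ell\le e_j\le h_j^{32}$. Write $U_j=U_{h_j}$ and $F_j=F_{h_j}$. With $\Lambda$ to be fixed below, define
\[
T_j=h_j^{1/2}+\frac\Lambda{d(1/h_j)},\qquad I_0=I,\qquad I_j=I_{j-1}[7h_j+4T_j].
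\]
We prove by induction that
\begin{equation}\label{eq:induction}
\nm{U-U_j}_{I_j}\le e_j.
\end{equation}
This holds for $j=0$. Let $j\ge1$, and assume it for all smaller indices. The constants below depend neither on $j$ nor on $\Lambda$. We use the identity
\begin{equation}\label{eq:telescope}
U_i-U_{i-1}=(U-U_{i-1})_{h_i}-(U-U_i)_{h_{i-1}}.
\end{equation}
For $1\le i<j$ it gives, on $I_i[2h_i]$,
\begin{equation}\label{eq:increments}
\nm{(U_i-U_{i-1})^{(m)}}_{I_i[2h_i]}\lesssim h_i^{-m}e_i,\qquad\sup\nm{(F_i-F_{i-1})^{(m)}}_{-1}\lesssim h_i^{-m-1/2}e_i.
\end{equation}
If $\ell<m\le r+1$, we sum the geometric series and add the term $U_0^{(m)}$. This gives
\[
h_{j-1}^m\nm{U_{j-1}^{(m)}}_{I_{j-1}[2h_{j-1}]}\lesssim e_{j-1}.
\]
Now write
\[
U-U_j=(U-U_{j-1})-(U-U_{j-1})_{h_j}+\bigl(U_{j-1}-(U_{j-1})_{h_j}\bigr),
\]
and apply \eqref{eq:taylor} with $m=r$ to the last term. We get $\nm{U-U_j}_{I_{j-1}[5h_j]}\lesssim e_j$. By \eqref{eq:telescope}, the bounds \eqref{eq:increments} then hold for $i=j$ as well, on the interval $I_{j-1}[7h_j]$. Summing once more gives \eqref{eq:flat2} on this interval, at scale $h_j$ and with $e=e_j$.

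On the same interval, we interpolate between \eqref{eq:increments} and \eqref{eq:Fh} by means of \eqref{eq:interp}. For $1\le i\le j$ this gives
\begin{equation}\label{eq:Yincr}
\sup\nm{(F_i-F_{i-1})^{(m)}}_Y\lesssim h_i^{-m-29/16}e_i^{1/8}\le h_i^{2-m}.
\end{equation}
Summing over $i$, we find
\[
\nm{F_j}_Y\le\delta+Ch_0^2,\qquad\nm{F_j^{(m)}}_Y\lesssim h_j^{1-m}\quad(1\le m\le r+1).
\]
So if $h_*$ is small, $u$ is $(B,e_j)$-flat on $I_{j-1}[7h_j]$ at scale $h_j$, with a constant $B$ that is independent of $j$ and $\Lambda$. We take $\Lambda$ from Proposition \ref{prop:improve} for this $B$, and decrease $h_*$ accordingly. That proposition then gives \eqref{eq:induction}.

Since $d$ is increasing, $\sum_{j\ge1}(7h_j+4T_j)\le C\vartheta(h_0)$. Thus $I_*$ is contained in every $I_j$. On $I_*$ we have $U=U_0+\sum_{i\ge1}(U_i-U_{i-1})$. By \eqref{eq:increments} this series converges in $H^{\ell-1}$. By the first inequality in \eqref{eq:Yincr}, its second component converges in $C^m(I_*;Y)$ for $m\le\ell/8-2$.
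\end{proof}

\begin{theorem}\label{th:small}
For every $R>0$ there are $C,h_*>0$ with the following property. Let $u$ be an admissible solution of size $R$, and let $I\subset(0,\infty)$ be an interval of length at most one. If
\[
\nm{v}_{I,0}+\nm{u}_{I,1}\le h^{33}
\]
for some $h\le h_*$, then $u\in C^\infty(I[C\vartheta(h)];H^3(\Omega))$, and $\nm{u(t)}_Z\le Ch^2$ on this interval.
\end{theorem}

\begin{proof}
First take $\ell=34$. Since $\nm{U}_I\lesssim h^{33}$, we have
\[
\nm{U-U_h}_{I[h]}+h^m\nm{U_h^{(m)}}_{I[h]}\lesssim h^{33}.
\]
Interpolating as in \eqref{eq:Yincr} gives $\nm{F_h^{(m)}(t)}_Y\lesssim h^{2-m}$ on $I[h]$ for all $m\ge0$. So for small $h$, Proposition \ref{prop:iterate} applies on $I[h]$ with $B_0=1$ and $\delta\lesssim h^2$. On $I_*=I[C\vartheta(h)]$ we obtain
\begin{equation}\label{eq:first}
U\in H^{33}(I_*;L^2\times H^{-1}),\qquad F\in C^1(I_*;Y),\qquad\nm{F}_Y\le Ch^2\le\delta_0/4.
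\end{equation}

Now let $\ell\ge34$ be arbitrary, with a corresponding mollifier, and let $I_1$ be a compact subinterval of $I_*$. By \eqref{eq:first} and \eqref{eq:taylor}, for all small $h_0$ we have, on $I_1$,
\begin{gather*}
\nm{F_{h_0}}_Y\le\delta_0/2,\qquad\nm{F_{h_0}^{(m)}}_Y\le B_0h_0^{1-m}\quad(1\le m\le r+1),\\
\nm{U-U_{h_0}}_{I_1}+h_0^m\nm{U_{h_0}^{(m)}}_{I_1}\le B_0h_0^{33}\quad(\ell<m\le r+1).
\end{gather*}
Here $B_0$ may depend on $u$, $\ell$ and $I_1$, but not on $h_0$. Hence Proposition \ref{prop:iterate} applies for all small $h_0$. Letting $h_0\to0$ and then $\ell\to\infty$, we conclude that $F\in C^\infty(I_*;Y)$. By \eqref{eq:coercive} with $G=F$, we have $u=\Theta(F)$. So $u\in C^\infty(I_*;Z)$ and $\nm{u}_Z\lesssim h^2$.

For the last spatial derivative, take the cutoff $\beta$ with an arbitrarily small $T$ and write
\[
Jv=\tau v+\bigl((1-\beta)k\bigr)*v+(\beta k)'*u.
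\]
The first two terms are smooth on $I_*[T]$ with values in $H^1_0$. So is the third, by \eqref{eq:kmoments} and \eqref{eq:apriori}, because all derivatives can be put on the kernel. Thus $F=-(Jv)'\in C^\infty(I_*;H^1_0)$, and Lemma \ref{lem:static}(iii) finishes the proof.
\end{proof}

\section{Disappearance of shocks}\label{sec:shocks}

We can now prove the main result.

\begin{theorem}\label{th:main}
Let $\Omega\subset\R^n$, $n\le3$, be a bounded smooth domain, and assume \eqref{K}, \eqref{D} and \eqref{W}. For every $R>0$ there is a time $T_*<\infty$ such that each admissible solution of \eqref{eq:main} with $\nm{u_0}_1+\nm{v_0}_1\le R$ satisfies
\[
u\in C^\infty\bigl((T_*,\infty);H^3(\Omega)\bigr),
\]
and $u(t)\to0$ in $C^1(\overline\Omega)$ as $t\to\infty$. If $E_0$ is sufficiently small in terms of $R$, one may take
\[
T_*=C\,\vartheta\bigl(CE_0^{1/66}\bigr),
\]
where $C$ depends only on $R$, $\Omega$ and the material. In particular, $T_*\to0$ as $E_0\to0$.
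\end{theorem}

\begin{proof}
Let $C$ and $h_*$ be as in Theorem \ref{th:small}, and take any $h\le h_*$ with $C\vartheta(h)<1/2$. By Lemma \ref{lem:decay} there is a time $t_h$, the same for all solutions of size $R$, such that $\nm{v(t)}+\nm{u(t)}_1\le h^{33}/2$ for almost every $t>t_h$. We apply Theorem \ref{th:small} to all intervals of length one in $(t_h,\infty)$. It shows that $u$ is smooth on $(t_h+C\vartheta(h),\infty)$ with values in $H^3$, and that $\nm{u(t)}_Z\le Ch^2$ there. As $h$ can be arbitrarily small, $u(t)\to0$ in $Z\subset C^1(\overline\Omega)$.

For the last assertion, note that $\nm{v(t)}+\nm{u(t)}_1\lesssim E_0^{1/2}$ for almost every $t>0$. So we may take $t_h=0$ when $h$ is a suitable constant multiple of $E_0^{1/66}$.
\end{proof}

Combining this with Lemma \ref{lem:models} and Theorem \ref{th:existence}, we obtain the nonlinear counterpart of the smoothing theorem of \cite{BO}.

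\begin{corollary}
Let $\mus$ and $\mue$ satisfy \eqref{T} and form a non-exceptional model with $0<\tau<\rho<\infty$. Assume \eqref{W} and \eqref{M}. Then \eqref{eq:main} has an admissible solution for all $u_0,v_0\in H^1_0$, and every admissible solution belongs to $C^\infty((T_*,\infty);H^3(\Omega))$ for some finite $T_*$. For data of size $R$ and small energy, one may take $T_*\lesssim E_0^\gamma$, where $\gamma=\min(1/2,1+\eta)/66$.
\end{corollary}

\begin{remark}
For $t>T_*$, the velocity, the strain and all their time derivatives are H\"older continuous on $\overline\Omega$. If $n=1$, then $H^3\subset C^2$ and the solution is classical. In all dimensions $\psi v$ is a valid test function in \eqref{eq:test} when $\psi$ is supported in $(T_*,\infty)$. So the energy inequality becomes the equality $E'+D=0$, and no further energy is lost in shocks.
\end{remark}

\begin{remark}
The exponent $3$ cannot be raised, even for the linear equation. Take $g(\eps)=\eps$ and $v_0=0$. The component of $u$ along a Dirichlet eigenfunction with eigenvalue $\lambda$ is that of $u_0$ multiplied by a function $a_\lambda(t)$. Its Laplace transform is $s\Psi^2/(s^2\Psi^2+\lambda)$, where $\Psi^2-\tau$ is the transform of $k$. As $\lambda\to\infty$, it follows that $\lambda a_\lambda\to-\nu$ in $\mathcal D'(0,\infty)$. Since $\nu>0$, a time average of $u$ with a smooth non-negative weight has exactly two more derivatives than $u_0$, however late it is taken. The same effect produces the permanent corner of the fundamental solution at $x=0$ found in \cite[Proposition 5.4]{BO}.
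\end{remark}

\section{Conclusion}

We have studied the system \eqref{eq:motion}--\eqref{eq:strain} for bounded viscoelastic solids with finite wave speed and nonlinear elastic response. Under the Dini condition \eqref{D}, every admissible weak solution is free of shocks after a finite time. It is then smooth in time and has the best spatial regularity that the memory allows. This covers the fractional Zener law of every order and all non-exceptional distributed-order solids with finite wave speed. The waiting time is uniform over bounded sets of data. It tends to zero with the energy, in agreement with the instantaneous smoothing of the linear theory.

We make no claim about regularity or uniqueness before the waiting time, and we have not treated unbounded bodies. We have also not proved that \eqref{D} is necessary. When $d(\omega)\asymp(\log\omega)^\gamma$, it is equivalent to the condition $d(\omega)/\log\omega\to\infty$ for smoothing of linear waves, but in general it is slightly stronger. Whether a shock can survive forever for a kernel that lies between these two conditions is left open.

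\end{document}
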